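# Blow-analytic equivalence determines the weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Fukui's conjecture that the blow-analytic type of a real weighted homogeneous polynomial with an isolated singularity determines its weights. The result holds in every dimension. The homeomorphism need not be semialgebraic, and no condition is imposed on its Jacobian. The proof uses a new invariant of analytic function germs, built from mod 2 Betti numbers and from the inverses of the multiplicities of a resolution modulo one another. We also classify Brieskorn polynomials up to blow-analytic equivalence in every dimension.

## 1. Introduction

### The problem

Kuo [Ku] introduced blow-analytic equivalence in order to classify real singularities. Call a *tower* a finite composition of blow-ups of real analytic manifolds along closed, nowhere dense analytic submanifolds. A homeomorphism germ $\varphi$ of $(\mathbb R^n,0)$ is *blow-analytic* if there are towers $\pi_1,\pi_2$ over neighbourhoods of $0$ such that $\varphi\circ\pi_1$ and $\varphi^{-1}\circ\pi_2$ are analytic (see e.g. [Ab]). Analytic germs $f,g:(\mathbb R^n,0)\to(\mathbb R,0)$ are *blow-analytically equivalent* if $f=g\circ\varphi$ for such a $\varphi$.

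This definition includes the Blow-analytic equivalence of Fichou and Shiota [FS]. By [BM] it includes blow-Nash and arc-analytic equivalence. It also includes equivalence by real modifications that extend to proper complex modifications, since Hironaka's Chow lemma [H] and principalization show that these are dominated by towers. The wider class of real modifications in [KP2] is covered only when they are dominated by towers.

Following [FS], $f$ and $g$ are *almost Blow-analytically equivalent* if $f\circ\pi_1=g\circ\pi_2\circ h$, where $\pi_1,\pi_2$ are towers with centres over the critical sets of $f,g$, and $h$ is an analytic isomorphism of their germs along the fibres over $0$.

A polynomial $f$ is *weighted homogeneous with weights* $q_i=w_i/d$ if $f(t^{w_1}x_1,\dots,t^{w_n}x_n)=t^df(x)$, where $w_i,d$ are positive integers. Saito [Sa] proved that the weights of a complex isolated singularity, normalized to lie in $(0,\frac12]$, are analytic invariants. Fukui conjectured that over $\mathbb R$ they are blow-analytic invariants ([Fu, Conjecture 9.2], [KP1, Question 1]).

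### Previous results

Abderrahmane [Ab] proved the conjecture for $n=2$. To my knowledge, the results for $n\ge3$ are the following.

Fichou and Fukui [FF] (for $n=3$) and Campesato [C1] (for all $n$) proved the invariance of the weights under two additional hypotheses:

- The polynomials are Newton non-degenerate and *convenient*, meaning that they contain a pure power of every variable.
- The equivalence is blow-Nash, meaning that $\varphi$ is also semialgebraic, with Jacobian determinant bounded away from $0$ and $\infty$.

For blow-analytic equivalence itself, Koike and Parusiński [KP1] classified Brieskorn polynomials in two variables, and in three variables apart from the families $\pm(x^p+y^{kp}+z^{kp})$ with $p$ even. The blow-Nash classification of Brieskorn polynomials is due to Fichou [Fi1] for $n=3$ and to Campesato [C2] in general.

### New results

Write $|F|\asymp|G|$ if $C^{-1}|F|\le|G|\le C|F|$ for some constant $C$.

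**Theorem A.** *Let $f,g\in\mathbb R[x_1,\dots,x_n]$ be weighted homogeneous with weights in $(0,\frac12]$, each with an isolated critical point at $0\in\mathbb R^n$. If $f$ and $g$ are blow-analytically equivalent, then they have the same weights up to order.*

*The same conclusion holds if only $|f|\asymp|g\circ\varphi|$ for a blow-analytic homeomorphism $\varphi$, or if $f$ and $g$ are almost Blow-analytically equivalent.*

Some normalization is needed, because $xy$ has weights $(q,1-q)$ for every $q$. Section 5 gives the statement for arbitrary weights.

If the complex singularities are also isolated, it follows that $f$ and $g$ have the same Milnor number, spectrum and complex topological type, since these depend only on the weights.

To define the invariant, let $\Lambda_0$ be the $\mathbb Q$-vector space generated by symbols $[q]$, $q\in\mathbb Q/\mathbb Z$, with relations $[-q]=-[q]$. Thus $[0]=[\frac12]=0$, and the $[q]$ with $0<q<\frac12$ form a basis. Put $\Lambda=\Lambda_0\oplus\mathbb Q[T]$. Define $\omega$ on finite unordered lists of non-negative integers by
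$$
\omega(a)=\Big[\frac1a\Big]+T^a\quad(a\ge1),\qquad
\omega(a,a')=\Big[\frac r{a'}\Big]+\Big[\frac{r'}a\Big]\quad(a,a'\ge1,\ ar+a'r'=1),
$$
and $\omega=0$ on all other lists. In particular $\omega$ vanishes on non-coprime pairs, on lists containing $0$, and on lists with three or more entries.

Let $\beta(X)\in\mathbb Z[u]$ be the virtual Poincaré polynomial of the real points of a variety $X$ [MP1, Fi1, MP2]. It is additive, multiplicative, and invariant under bijections with Zariski-constructible graph. For smooth projective $X$ it is the mod 2 Poincaré polynomial of $X(\mathbb R)$. Put $b(X)=\beta(X)|_{u=1}$.

Given a nonzero germ $f$, take a log resolution $\pi:V\to\operatorname{Spec}\mathbb R\{x\}$ that is an isomorphism over $\{f\ne0\}$. Write $\operatorname{div}(f\circ\pi)=\sum N_iH_i$, and put
$$
H_I^\circ=\bigcap_{i\in I}H_i\setminus\bigcup_{j\notin I}H_j,\qquad N_I=(N_i)_{i\in I}.
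$$
Define
$$
W(f)=\sum_I b\big(H_I^\circ\cap\pi^{-1}(0)\big)\,\omega(N_I)\in\Lambda. \tag{1}
$$

**Theorem B.** *$W(f)$ does not depend on the resolution. For arbitrary nonzero analytic germs, $W(f)=W(g)$ if $|f|\asymp|g\circ\varphi|$ for a blow-analytic homeomorphism $\varphi$, or if $f$ and $g$ are almost Blow-analytically equivalent.*

**Theorem C.** *If $f$ is weighted homogeneous with weights $q_1,\dots,q_n$ and has an isolated critical point at $0\in\mathbb R^n$, then the $\Lambda_0$-component of $W(f)$ is $[q_1]+\dots+[q_n]$.*

For example, $x^2y+y^4$ has weights $\frac38,\frac14$. Its exceptional curves have multiplicities $3,4,8$, with $b(H_i^\circ)=0,1,-1$. The crossings have multiplicities $(4,8),(8,3),(8,1),(3,1)$. So the $\Lambda_0$-component of (1) is
$$
[\tfrac14]-[\tfrac18]+\big([\tfrac38]-[\tfrac13]\big)+[\tfrac18]+[\tfrac13]=[\tfrac38]+[\tfrac14].
$$

**Theorem D.** *Two Brieskorn polynomials $\sum_{i=1}^n\pm x_i^{p_i}$, with all $p_i\ge2$, are blow-analytically equivalent if and only if both of the following hold:*

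1. *They have the same exponents up to order.*
2. *For each even exponent $p$ that is not a multiple of an odd exponent, they have the same number of positive terms of degree $p$.*

Section 7 shows that the Fukui invariants and the zeta functions of [KP1] and [Fi1] do not determine the weights, even for $n=3$.

### Method and sources of ideas

There are two obstacles. First, a blow-analytic homeomorphism need not preserve the orders of Jacobians, on which motivic zeta functions depend. Formula (1) does not involve these orders.

Second, the homeomorphism need not be semialgebraic, so the sets arising in a cut-and-paste argument in $\mathbb R^n$ are only subanalytic. We work instead on the fibre product of the two towers, which is an analytic set.

The $T$-component of $W$ is a real analogue of A'Campo's formula. In the Nash setting, Fichou [Fi2] had already observed that evaluation at $u=1$ removes the dependence on Jacobians. The symbol $\omega(a,a')$ is in the spirit of Dedekind reciprocity and of the symbols of [KPT]. Constructing additive invariants by weak factorization follows [Bi] and [MP1]. The factors $1/c$ in Section 4 are those of the topological zeta function [DL].

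## 2. A lemma on cones

Let $\sigma$ be a full-dimensional simplicial rational cone in a lattice $L$, and let $\sigma_0$ be a unimodular face of codimension $c\ge1$. Let $N\in L^\vee$ be non-negative on $\sigma$ and zero on $\sigma_0$. Let $\Delta$ be a unimodular subdivision of $\sigma$ with $\sigma_0\in\Delta$.

For a maximal cone $\tau\in\Delta$, let $N_\tau$ be the list of values of $N$ on those primitive generators of $\tau$ that are not in $\sigma_0$. Put $\Omega=\sum_\tau\omega(N_\tau)$.

**Lemma 2.1.**

(a) *Suppose $c=2$ and $N$ is primitive. Complete $N$ to a basis $(N,z)$ of $\sigma_0^\perp\cap L^\vee$. Let $v,v'$ span the rays of $\sigma$ outside $\sigma_0$, ordered so that $N(v)z(v')-N(v')z(v)>0$. Then*
$$
\Omega=\Big[\frac{z(v')}{N(v')}\Big]-\Big[\frac{z(v)}{N(v)}\Big],
$$
*where a fraction with denominator $0$ is read as $0$.*

(b) *If $c=1$ and $N$ is $k$ times a primitive form, with $k\ge2$, then $\Omega=\omega(k)$.*

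(c) *If $\sigma$ is unimodular, then $\Omega=\omega(N_\sigma)$.*

*Proof.* Each $\tau$ meets $\sigma_0$ in a face, so $N_\tau$ has at least $c$ entries. If $c\ge3$ or $N=0$, everything vanishes.

Let $c=2$. Only cones containing $\sigma_0$ can contribute. They project to a unimodular subdivision of the plane cone $\sigma/\sigma_0$. For each of them, the gcd of the two entries of $N_\tau$ is the divisibility of $N$. Hence $\Omega=0$ if $N$ is not primitive.

If $N$ is primitive, consecutive generators have $(N,z)$-coordinates $(a,s)$ and $(a',s')$ with $as'-a's=1$. Then
$$
\omega(a,a')=[s'/a']-[s/a].
$$
This also holds when one of $a,a'$ is $0$, because the other is then $1$. The sum telescopes, which proves (a). In both cases $\Omega$ is independent of $\Delta$, which proves (c) for $c=2$.

Let $c=1$, and let $N$ be $k\ge1$ times a primitive form. Exactly one maximal cone contains $\sigma_0$, and its list is $(k)$. Every other contributing cone meets $\sigma_0$ in a facet $\sigma_1$ of $\sigma_0$. Since $\omega(0,k)=0$, the sum over these cones for fixed $\sigma_1$ is the quantity $\Omega$ of the pair $(\sigma,\sigma_1)$. By the case $c=2$, it is zero if $k\ge2$, and it equals $\omega(0,k)=0$ if $\sigma$ is unimodular. ∎

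## 3. An additive invariant of schemes with a function

Let $Y$ be quasi-projective over an excellent $\mathbb Q$-algebra, and let $F$ be a regular function on $Y$. Let $\mathcal K(Y)$ be the Grothendieck group of $Y$-schemes of finite type, modulo the relations $[X\times\mathbb G_m]=0$.

In $\mathcal K(Y)$, a torsor under a split torus of positive dimension has class $0$, and $[X\times\mathbb P^{c-1}]=c[X]$. For $U\subset Y$ open we have $\mathcal K(Y)=\mathcal K(U)\oplus\mathcal K(Y\setminus U)$. Equalities in $\mathcal K(Y)$ can therefore be checked on a Zariski open cover.

Let $S$ be a regular quasi-projective $Y$-scheme. A *compactification* of $S$ is a regular projective $Y$-scheme $V$ containing $S$ as a dense open subscheme. It is *good* if $H=V\setminus S$ is a simple normal crossings (snc) divisor. We use two known results.

**Resolution** ([T1], [T2, Theorem 1.1.9], with [RG]). Good compactifications exist. Given a regular closed $C\subset S$, one can choose $V$ so that $\overline C$ is regular and has simple normal crossings with $H$. Any two compactifications are dominated by a good one which, over each of them, is the blow-up of an ideal that is trivial on $S$.

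**Weak factorization** ([AT, Theorem 1.2.1]). Such a blow-up $V'\to V$ factors into blow-ups and blow-downs with regular centres disjoint from $S$, through regular schemes projective over $V$. If $V$ and $V'$ are good, the intermediate boundaries are normal crossings divisors, and the centres have normal crossings with them.

The intermediate boundaries are not asserted to be *simple*. Step 2 below deals with this.

Suppose $F$ is invertible on $S$. For a good compactification with boundary components $H_i$, put $N_i=\operatorname{ord}_{H_i}F\ge0$ and
$$
\mathbf W(V)=\sum_I[H_I^\circ]\otimes\omega(N_I)\in\mathcal K(V)\otimes\Lambda.
$$

**Proposition 3.1.** *The image $\mathbf W_Y(S,F)$ of $\mathbf W(V)$ in $\mathcal K(Y)\otimes\Lambda$ does not depend on $V$.*

*Proof.* We use toroidal modifications of normal crossings pairs. These are the modifications given étale-locally by subdividing the cone spanned by the branches; see [Ka, Ni].

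*Step 1.* Let $D$ be a divisor on $V$ such that $H+D$ is reduced and snc. Let $V_1\to V$ be the toroidal modification of $(V,H+D)$ given by a unimodular subdivision, and suppose it is an isomorphism over $S$. We claim that $\mathbf W(V_1)$ maps to $\mathbf W(V)$.

Let $B\subset H$ be a connected stratum of $H+D$, with cone $\sigma$. The face $\sigma_0$ spanned by the components of $D$ is not subdivided. Near $B$, the function $F$ is a unit times a monomial, so it defines a linear form $N$ that vanishes on $\sigma_0$.

The strata of $V_1$ over $B$ correspond to the cones $\tau$ that meet the interior of $\sigma$. Each is a torsor over $B$ under a split torus of dimension $\dim\sigma-\dim\tau$. So the part of $\mathbf W(V_1)$ over $B$ is $[B]\otimes\Omega$. By Lemma 2.1(c), this is the part of $\mathbf W(V)$ over $B$.

*Step 2.* For a compactification $V$ with normal crossings boundary $H$, let $V^\flat\to V$ be the barycentric modification. It is obtained by blowing up the locus where $H$ has the most branches, then the strict transform of the next such locus, and so on. The result is a good compactification. If $V$ is already good, then $\mathbf W(V^\flat)$ maps to $\mathbf W(V)$ by Step 1.

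By resolution and weak factorization it now suffices to prove the following. If $V'=\operatorname{Bl}_ZV$, where $Z\subset H$ is regular and has normal crossings with $H$, then $\mathbf W(V'^\flat)$ and $\mathbf W(V^\flat)$ have the same image in $\mathcal K(V)\otimes\Lambda$.

This statement is Zariski-local on $V$, and it is clear away from $Z$. Let $p\in Z$. The conormals of the geometric branches of $H$ that contain $Z$ span a Galois-stable subspace of the conormal space of $Z$ at $p$. This subspace is therefore defined over the residue field. Lift a basis of a complement to elements $y_1,\dots,y_e$ of the ideal of $Z$, and put $D=\{y_1\cdots y_e=0\}$. After shrinking $V$, each $\{y_j=0\}$ is regular, $H+D$ has normal crossings, and $Z$ is étale-locally an intersection of branches of $H+D$.

Both $V^\flat$ and $V'^\flat$ are now toroidal modifications of $(V,H+D)$. On each of them the reduced total transform of $H+D$ is snc, because the boundary components and the strict transforms of the $\{y_j=0\}$ are regular.

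The normalized closure of $S$ in $V^\flat\times_VV'^\flat$ is given étale-locally by the common refinement of the two subdivisions. Hence it is a toroidal modification of both. Resolve it by a subdivision that leaves unimodular cones unchanged. The result is still an isomorphism over $S$, and two applications of Step 1 finish the proof. ∎

**Proposition 3.2.** *The invariant $\mathbf W_Y(\,\cdot\,,F)$ extends uniquely to all quasi-projective $Y$-schemes so that it is additive over locally closed partitions and vanishes on schemes on which $F=0$. For a vector bundle $\mathcal E$ of rank $c$ on $X$,*
$$
\mathbf W_Y(\mathbb P(\mathcal E),F)=c\,\mathbf W_Y(X,F).
$$

*Proof.* Let $S$ be regular with $F$ invertible, and let $C\subset S$ be closed and regular. We show that
$$
\mathbf W_Y(S,F)=\mathbf W_Y(C,F)+\mathbf W_Y(S\setminus C,F). \tag{2}
$$
We may assume that $C$ is nowhere dense. Choose a good $V$ in which $\overline C$ is regular and has simple normal crossings with $H$. No component of $\overline C$ lies in $H$, so $\overline C$ is transverse to all strata. Thus $\overline C$ is a good compactification of $C$, and it gives $\sum[H_I^\circ\cap\overline C]\otimes\omega(N_I)$.

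The blow-up of $V$ along $\overline C$ is a good compactification of $S\setminus C$. Its new boundary components have $N=0$, so the terms involving them vanish. It therefore gives $\sum[H_I^\circ\setminus\overline C]\otimes\omega(N_I)$. This proves (2).

For general $X$, filter $X\setminus\{F=0\}$ by closed subsets with regular successive differences, and add their invariants. Any two such filtrations have a common refinement, which can be chosen compatible with any given finite partition. Repeated use of (2) shows that refining does not change the sum.

For the last assertion, trivialize $\mathcal E$ on the strata and use the compactifications $V\times\mathbb P^{c-1}$. ∎

Good compactifications pull back to good compactifications under regular morphisms. So $\mathbf W_Y$ commutes with regular base change, and in particular with étale base change. It also commutes with push-forward along projective morphisms of the base.

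## 4. Blow-analytic invariance

Consider germs $(M,K)$ of real analytic manifolds along compact sets $K=\{\rho=0\}$, with $\rho$ analytic. This class is closed under products, closed submanifolds and blow-ups.

Let $A$ be the ring of analytic function germs along $K$. We use the following standard facts ([Fr], [Ma, §40], [ABR, Chapter VIII]).

- $A$ is Noetherian, regular and excellent.
- Its maximal ideals are the points $x\in K$, and its completion at $x$ is $\widehat{\mathcal O}_{M,x}$.
- The ring of a closed submanifold $C$ is $A/I_C$, by Cartan's theorems.

The equations of a projective $A$-scheme $V$ define an analytic germ $V^{\rm an}\subset M\times\mathbb P^r(\mathbb R)$ along the compact set $V(\mathbb R)\subset K\times\mathbb P^r(\mathbb R)$. At points of $V(\mathbb R)$, the two have the same completed local rings. Hence a regular $V$ gives a manifold germ, and an snc divisor gives an analytic normal crossings divisor. If $V$ is regular and $\rho=0$ on $V$, then $V^{\rm an}=V(\mathbb R)$ is a compact manifold.

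**Lemma 4.1.** *There is a unique homomorphism $b:\mathcal K(\operatorname{Spec}A)\to\mathbb Z$ such that:*

1. *$b(X)=0$ if $X(\mathbb R)=\emptyset$;*
2. *$b(P)=\dim H_*(P(\mathbb R);\mathbb F_2)$ if $P$ is regular and projective over $A/(\rho)$.*

*It does not depend on the choice of $\rho$.*

*Proof.* This is the argument of [MP1]. We must have $b(X)=b(X\cap\{\rho=0\})$, so we consider quasi-projective schemes over $A/(\rho)$. We use induction on the dimension of a projective closure.

For regular $X$, choose a compactification $P$ and put $b(X)=b(P)-b(P\setminus X)$. Suppose $P'$ is the blow-up of $P$ along a regular $C\subset P\setminus X$, with exceptional divisor $E$. The mod 2 blow-up formula for compact manifolds gives
$$
b(P')-b(E)=b(P)-b(C).
$$
By additivity in lower dimensions, $P$ and $P'$ give the same value for $b(X)$. By weak factorization, all compactifications do.

For general reduced $X$, put $b(X)=b(U)+b(X\setminus U)$, with $U$ dense, open and regular. Independence of $U$ and additivity follow from additivity in lower dimensions.

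The regular projective schemes generate the Grothendieck group. This gives uniqueness. It also gives $b(X\times\mathbb G_m)=0$, since $b(P\times\mathbb P^1)=2b(P)$.

If $X$ is regular and has no real points, then $P(\mathbb R)=\emptyset$, because the boundary is nowhere dense in this manifold. Property 1 follows by induction. Given two choices $\rho,\rho'$, property 1 lets us compute both homomorphisms over $A/(\rho,\rho')$, where they agree. ∎

For $(M,K)=(\mathbb R^n,0)$, the number $b(X)$ is $\beta|_{u=1}$ of the fibre of $X$ over $0$.

A locally closed subset $S\subset\operatorname{Spec}A$ defines a set germ $S^{\rm an}\subset(M,K)$. A *constructible function* is a function germ $\alpha=\sum c_k\mathbf 1_{S_k^{\rm an}}$ with $c_k\in\mathbb Q$. For $F\in A$ put
$$
W_M(\alpha;F)=\sum_k c_k\,b\big(\mathbf W_{\operatorname{Spec}A}(S_k,F)\big)\in\Lambda.
$$

We also attach a constructible function $\theta_\pi$ to each tower $\pi$. We may assume that every centre has pure codimension. For one blow-up with centre of codimension $c$, let $\theta_\pi$ be $1/c$ on the exceptional divisor and $1$ elsewhere. For compositions, put $\theta_{\pi\circ\pi'}=(\theta_\pi\circ\pi')\,\theta_{\pi'}$.

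**Proposition 4.2.**

(a) *$W_M(\alpha;F)$ is well defined. It vanishes if $\alpha$ is supported in $\{F=0\}$.*

(b) *If $|F|\asymp|G|$ on $\{\alpha\ne0\}$, then $W_M(\alpha;F)=W_M(\alpha;G)$.*

(c) *If $C\subset M$ is a closed submanifold, then $W_M(\mathbf 1_C\,\alpha;F)=W_C(\alpha|_C;F|_C)$.*

(d) *If $\pi:M'\to M$ is a tower, then $W_{M'}\big(\theta_\pi\cdot(\alpha\circ\pi);F\circ\pi\big)=W_M(\alpha;F)$.*

*Proof.* (a) By additivity we may take the $S_k$ disjoint and regular, with $F$ zero or invertible on each. It suffices to show that such an $S$ contributes $0$ when $F$ is invertible on it and the germ $S^{\rm an}$ is empty.

Let $V$ be a good compactification of $S$. Every point of $V(\mathbb R)$ is a limit of points of $V^{\rm an}\setminus H^{\rm an}$, and these map into $S^{\rm an}$. Hence $V(\mathbb R)=\emptyset$, and all $b(H_I^\circ)$ vanish.

(b) We may assume that $\alpha=\mathbf 1_{S^{\rm an}}$, where $S$ is regular and each of $F,G$ is zero or invertible on $S$. If both are zero there is nothing to prove. If exactly one is zero, then $S^{\rm an}$ is empty.

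Otherwise use one good compactification for both functions. Near a real point of $H_I^\circ$, each of $F,G$ is an analytic unit times a monomial in the equations of the $H_i$, $i\in I$. Since $|F|\asymp|G|$ off $H$, the exponents agree. Strata without real points contribute $0$.

(c) Both sides are computed from the same $A/I_C$-schemes.

(d) It suffices to treat one blow-up, along $C$ of codimension $c$, and $\alpha=\mathbf 1_{S^{\rm an}}$. Let $p:\mathcal M\to\operatorname{Spec}A$ be the blow-up of $I_C$. Then $\mathcal M^{\rm an}=M'$. The map $p$ is an isomorphism off $C$ and the projectivization of a rank $c$ bundle over $C$. By Proposition 3.2, over $\operatorname{Spec}A$ we have
$$
\mathbf W(S,F)=\mathbf W\big(p^{-1}(S\setminus C),F\big)+\tfrac1c\,\mathbf W\big(p^{-1}(S\cap C),F\big). \tag{3}
$$
It remains to compare the computation over $A$ with the computation over the ring $A'$ of $(M',\pi^{-1}K)$.

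Embed $\mathcal M$ in $\mathbb P^r_A$. The affine open subset $\{\sum t_i^2\ne0\}$ contains all real points, and its regular functions are analytic on $M'$. This defines a morphism $\iota:\operatorname{Spec}A'\to\mathcal M$. It induces a homeomorphism on real points, and isomorphisms of completed local rings at the closed points of $\operatorname{Spec}A'$. Since $\mathcal M$ is excellent, $\iota$ is regular [Ma, §33]. Hence $\mathbf W$ commutes with $\iota^*$.

The homomorphism $b$ is also preserved by $\iota^*$. It suffices to check this on a regular projective $\mathcal M$-scheme $P$ on which $\rho=0$. In that case $\iota^*P$ is regular and projective over $A'/(\rho)$, and it has the same manifold of real points. Applying $b$ to (3) now gives (d). ∎

**Proof of Theorem B.** Formula (1) equals $W_{\mathbb R^n}(1;f)$, so it does not depend on the resolution.

Suppose $|f|\asymp|g\circ\varphi|$. Choose towers $\pi_i:M_i\to(\mathbb R^n,0)$ such that $\varphi\circ\pi_1$ and $\varphi^{-1}\circ\pi_2$ are analytic. Regard $M_i$ as a germ along $\pi_i^{-1}(0)$. Put
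$$
\theta_i=\theta_{\pi_i},\qquad F_1=f\circ\pi_1,\qquad F_2=g\circ\pi_2,
$$
and use the same letters for their pull-backs to products. Let
$$
R=\{(p_1,p_2)\in M_1\times M_2:\ \varphi(\pi_1(p_1))=\pi_2(p_2)\}.
$$

The graph $\Gamma$ of $\varphi\circ\pi_1$ is a closed submanifold of $M_1\times(\mathbb R^n,0)$, isomorphic to $M_1$. The set $R$ is its preimage under the tower $\mathrm{id}\times\pi_2$, whose function $\theta$ is $\theta_2$. Applying (d), then (c), then (d), we obtain
$$
W(f)=W_{M_1}(\theta_1;F_1)=W_{M_1\times\mathbb R^n}(\mathbf 1_\Gamma\theta_1;F_1)=W_{M_1\times M_2}(\mathbf 1_R\theta_1\theta_2;F_1).
$$
The same set $R$ is the preimage of the graph of $\varphi^{-1}\circ\pi_2$ under $\pi_1\times\mathrm{id}$. Hence
$$
W(g)=W_{M_1\times M_2}(\mathbf 1_R\theta_1\theta_2;F_2).
$$
On $R$ we have $|F_1|\asymp|F_2|$, so (b) gives $W(f)=W(g)$.

For an almost Blow-analytic equivalence, the centres lie over the zero sets of $f$ and $g$. So $\theta_i=1$ off $\{F_i=0\}$. By (a) and (d), $W(f)=W_{M_1}(1;F_1)$ and $W(g)=W_{M_2}(1;F_2)$. The isomorphism $h$ identifies these. ∎

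## 5. Weighted homogeneous polynomials

Let $f$ be as in Theorem C, with $q_i=w_i/d$ and $\gcd(w_1,\dots,w_n)=1$. Every variable occurs in $f$, since otherwise its axis would be critical. As $f$ has no linear term, $w_i<d$ for all $i$.

Let $Y\to\mathbb A^n_{\mathbb R}$ be the weighted blow-up with weights $w$, and let $F$ be the pull-back of $f$. The fibre over $0$ is the weighted projective space $\mathbb P(w)$. It is the disjoint union of the split tori
$$
O_I=\{y_i\ne0\iff i\in I\},\qquad\emptyset\ne I\subset\{1,\dots,n\},
$$
of dimension $|I|-1$. Let $Z\subset\mathbb P(w)$ be the zero set of $f$, and put $\ell_I=\gcd(w_i:i\in I)$. We prove the following precise form of Theorem C:
$$
W(f)=\sum_{i=1}^n[q_i]+\sum_I b(O_I\setminus Z)\,T^{d/\ell_I}. \tag{4}
$$

*Proof.* For locally closed $P\subset Y$, let $W_P$ be the value of $b=\beta|_{u=1}$ on the restriction of $\mathbf W_Y(Y,F)$ to $P$. By Proposition 3.1, $W_P$ can be computed from a log resolution of $F$ over any Zariski neighbourhood of $P$. The morphism $Y\to\mathbb A^n$ is projective and is an isomorphism off $0$, and $\operatorname{Spec}\mathbb R\{x\}\to\mathbb A^n$ is regular. Hence $W(f)=\sum_IW_{O_I}$.

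Fix $I$ and write $\ell=\ell_I$. Choose a Laurent monomial $m$ in $(y_i)_{i\in I}$ of weighted degree $\ell$, and let $G=\{m=1\}\subset\mathbb G_m^I$. The toric chart of $Y$ around $O_I$ is
$$
G\times U_\sigma,\qquad U_\sigma=\mathbb A^{1+n-|I|}/\mu_\ell.
$$
Here $\mu_\ell$ acts on the coordinates $s$ and $y_j$ ($j\notin I$) with weights $-1$ and $w_j$. The map to $\mathbb A^n$ is $x_i=s^{w_i}y_i$, so
$$
F=s^df(y).
$$
We have $O_I=G\times\{o\}$, where $o$ is the torus-fixed point of $U_\sigma$.

The cone $\sigma$ has rays $v_s$ and $v_j$ ($j\notin I$). The facet $\sigma'$ spanned by the $v_j$ is unimodular, because $\mu_\ell$ acts freely where $s\ne0$. Choose a projective toric resolution $\widetilde U\to U_\sigma$ that does not subdivide $\sigma'$. Its fibre over $o$ is a union of split torus orbits. Only the fixed points contribute, and these correspond to the maximal cones of the subdivision.

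The locus in $O_I$ where all partial derivatives of $f$ vanish has no real points, since a real point of $G$ is a nonzero point of $\mathbb R^n$. So this locus contributes $0$. Partition the rest of $O_I$ into locally closed sets $P$ of the following three kinds.

*Case 1: $f\ne0$ on $P$.* Then $f$ contains a monomial in the variables indexed by $I$, so $\ell\mid d$. Both $f$ and $s^d$ are $\mu_\ell$-invariant, and $f$ is a unit near $P$. Hence $G\times\widetilde U$ is a log resolution near $P$.

The linear form of the monomial $s^d$ is $d/\ell$ times the primitive form of $s^\ell$. Since $\ell<d$, we have $d/\ell\ge2$. Lemma 2.1(b), with $\sigma_0=\sigma'$, gives
$$
W_P=b(P)\big([\ell/d]+T^{d/\ell}\big).
$$

*Case 2: $f=0$ and $\partial_if\ne0$ on $P$, for some $i\in I$.* Again $\ell\mid d$ and $f$ is invariant. The Euler vector field $\sum_{i\in I}w_iy_i\partial_i$ is transverse to $G$ and annihilates $f$ along $P$. So $f|_G$ has nonzero differential along $P$.

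Thus, near the preimage of $P$ in $G\times\widetilde U$, the divisor $\{f=0\}$ is smooth and transverse to all toric strata. It contains that preimage, so every list $N_\tau$ from Case 1 acquires one more entry, equal to $1$. Only the maximal cone containing $\sigma'$ can now contribute. Hence
$$
W_P=b(P)\,\omega(d/\ell,1)=b(P)[\ell/d].
$$

*Case 3: $f=0$ and $\partial_jf\ne0$ on $P$, for some $j\notin I$.* Then $f$ contains $y_j$ times a monomial in the variables indexed by $I$, so $w_j\equiv d\pmod\ell$.

Replacing the coordinate $y_j$ by $f(y)$ defines a $\mu_\ell$-equivariant self-map of $G\times\mathbb A^{1+n-|I|}$. It is étale along $P\times\{0\}$ and is the identity on that set. The induced self-map of $G\times U_\sigma$ is also étale along $P$, as one sees by taking invariants in the completed local rings at geometric points. It pulls the monomial $s^dy_j$ back to $F$. So we may compute $W_P$ using this monomial.

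Let $\sigma_0$ be the face spanned by the $v_k$ with $k\notin I\cup\{j\}$. The characters orthogonal to $\sigma_0$ are the $s^ay_j^c$ with $a\equiv w_jc\pmod\ell$. They have the basis
$$
N=s^dy_j,\qquad z=s^\ell.
$$
In the coordinates $(N,z)$, the rays $v_j$ and $v_s$ have directions $(1,0)$ and $(d,\ell)$. Lemma 2.1(a) gives
$$
W_P=b(P)[\ell/d].
$$

Adding the three cases, we get
$$
W_{O_I}=b(O_I)[\ell_I/d]+b(O_I\setminus Z)\,T^{d/\ell_I}.
$$
Finally, $b(O_I)=0$ for $|I|>1$. For $I=\{i\}$, the orbit $O_I$ is a point and $\ell_I/d=q_i$. This proves (4). ∎

**Proof of Theorem A.** By Theorems B and C, the sum $\sum[q_i]$ is the same for $f$ and $g$. The $[q]$ with $0<q<\frac12$ are linearly independent, so the weights below $\frac12$ agree, with multiplicity. All remaining weights equal $\frac12$, and each polynomial has $n$ weights. ∎

**Arbitrary weights.** Let $\nu(q)$ be the number of variables of weight $q$. For $q>\frac12$, restrict $\operatorname{grad}f$ to the coordinate subspace of weight $q$. By degree, this restriction is a linear map to $\mathbb R^{\nu(1-q)}$. It is injective because the critical point is isolated. Hence $\nu(q)\le\nu(1-q)$.

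We may therefore pair each weight $q>\frac12$ with a weight $1-q$, and replace each such pair by $(\frac12,\frac12)$. This does not change $\sum[q_i]$. So Theorem A holds for arbitrary weights after this replacement.

## 6. Brieskorn polynomials

**Proof of Theorem D.** By the main theorem of [C2], conditions 1 and 2 imply arc-analytic equivalence, and hence blow-analytic equivalence.

Conversely, let $f$ and $g$ be blow-analytically equivalent. Theorem A gives condition 1.

For a Brieskorn polynomial $h$, let $h_p$ be the sum of its terms whose exponents divide $p$, regarded as a polynomial in those variables only. Let $\chi_p(h)$ be the sum of the coefficients of $T^k$ in $W(h)$ over all $k\mid p$. In (4) we have $d/\ell_I=\operatorname{lcm}(p_i:i\in I)$. Therefore
$$
\chi_p(h)=\frac{\beta(\{h_p\ne0\})}{u-1}\bigg|_{u=1}.
$$

Deleting a pair of terms $x^k-y^k$ with $k$ even does not change this number. Indeed, as observed in [C2], the polynomial map
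$$
(x,y)\mapsto(X,X')=\Big(x-y,\ \frac{x^k-y^k}{x-y}\Big)
$$
is a bijection of $\mathbb R^2$: for fixed $x-y$, the second component is a strictly increasing polynomial in $y$. For a polynomial $h'$ in $m$ further variables, separating $X\ne0$ from $X=0$ gives
$$
\beta(\{XX'+h'\ne0\})=(u-1)^2u^m+u\,\beta(\{h'\ne0\}).
$$
Dividing by $u-1$ and putting $u=1$ proves the claim.

Let $s_p$ denote the sum of the signs of the terms of degree $p$. Suppose condition 2 fails, and take the least exponent $p$ for which it fails. Every exponent $k$ dividing $p$ is even and is not a multiple of an odd exponent. So $s_k(f)=s_k(g)$ for every such $k<p$.

The polynomials $f(x)-f_p(y)$ and $g(x)-f_p(y)$, with new variables $y$, are blow-analytically equivalent through $\varphi\times\mathrm{id}$. In the first, all terms with exponents dividing $p$ can be deleted in pairs, so $\chi_p=0$. In the second, the deletions leave a definite form in $r=|s_p(g)-s_p(f)|>0$ variables, so
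$$
\chi_p=\frac{u^r-1}{u-1}\bigg|_{u=1}=r.
$$
This contradicts Theorem B. ∎

## 7. The zeta functions do not determine the weights

**Proposition 7.1.** *The isolated singularities*
$$
f=x^3+y^9+yz^2,\qquad g=x^3+y^3+yz^3
$$
*have the same naive and signed zeta functions in the sense of [Fi1]. Their weights are $(\frac13,\frac19,\frac49)$ and $(\frac13,\frac13,\frac29)$, so they are not blow-analytically equivalent.*

These zeta functions determine those of [KP1], by putting $u=-1$. They also determine the Fukui invariants, since $\beta$ vanishes only on the empty set.

*Proof.* Let $h$ be any weighted homogeneous polynomial with an isolated critical point. For $c\in\{0,\pm1\}$ put
$$
P_m^c=u^{-nm}\,\beta\big\{\gamma\in(t\mathbb R[t]/t^{m+1})^n:\ h(\gamma)\equiv ct^m\big\},\qquad P_0^0=1.
$$
The zeta functions have coefficients $P_m^{\pm1}$ and $P_{m-1}^0-P_m^0$.

For rational $r>0$, put $s(r)=\sum\lfloor rq_i\rfloor$. Let $L_r$ be the coordinate subspace of the variables with $rq_i\in\mathbb Z$, and put $\beta_r^c=\beta(L_r\cap\{h=c\})$.

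Sort the arcs by $r=\min_i(\operatorname{ord}\gamma_i)/q_i$. Those with $r\ge m$ contribute $u^{-s(m)}\beta_m^c$.

For $r<m$, the leading vector $\xi\in L_r\setminus\{0\}$ must satisfy $h(\xi)=0$. Take the first $j$ with $\partial_jh(\xi)\ne0$. For each integer $k$ with $r<k\le m$, the condition on the coefficient of $t^k$ in $h(\gamma)$ determines, successively, the coefficient of $t^{k-r+rq_j}$ in $\gamma_j$. Hence
$$
P_m^c=u^{-s(m)}\beta_m^c+\sum_{0<r<m}u^{-s(r)-m+\lfloor r\rfloor}(\beta_r^0-1).
$$
For $r\notin\mathbb Z$, the polynomial $h$ vanishes on $L_r$, and these terms telescope. We obtain
$$
u^mP_m^c=1+\sum_{k=1}^{m-1}e_k^0+e_m^c,\qquad e_k^c=u^{k-s(k)}\big(\beta_k^c-u^{\dim L_k-1}\big).
$$

Now take $h=f$ or $g$. If $3\mid k$, then $x$ is a coordinate on $L_k$, and $h=c$ can be solved uniquely for $x$. So $e_k^c=0$ for both polynomials.

If $3\nmid k$, then $L_k=0$ for both. Their values of $s(k)$ agree, because
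$$
\lfloor k/9\rfloor+\lfloor4k/9\rfloor=\lfloor k/3\rfloor+\lfloor2k/9\rfloor
$$
for $k\equiv1,2,4,5,7,8\pmod 9$. Thus all the $e_k^c$ agree. ∎
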